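# Nuclear-Norm Regularization with General Convex Losses: Optimal Entrywise Guarantees without Smoothness

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the entrywise error of nuclear-norm regularized estimation of an incoherent low-rank matrix under a general convex loss. The loss need not be differentiable or strongly convex. It suffices that it is locally Lipschitz, grows quadratically in expectation, and has a nondegenerate score. For bounded rank and incoherence, we prove that every minimizer attains the optimal entrywise rate $\sqrt{\log n/(np)}$ at sampling rate $p$, as soon as $np\gtrsim\log n$. Nothing is assumed about the singular values. For growing rank $r$ the bound carries a factor $r^2$, which cannot be improved for this estimator.

In particular, quantile matrix completion and principal component pursuit are entrywise optimal without smoothing, without moment assumptions, and with any fixed fraction of symmetric outliers. The main new tool is a planting argument that gives leave-one-out stability from the randomness of the data, in place of curvature.

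## 1 Introduction

Many estimators of a low-rank matrix $M^*$ take the form

$$\hat M\in\arg\min_M\ \sum_{i,j}f_{ij}(M_{ij})+\lambda\|M\|_*,$$

where $f_{ij}$ is a convex loss built from the data at position $(i,j)$. Examples are matrix completion, latent space network models, quantile factor models and robust principal component analysis (PCA). The Frobenius error of $\hat M$ is well understood for broad classes of losses. A statement about one node, one user or one missing entry requires the much finer entrywise error.

Chen et al. (2020) controlled the entrywise error for the squared loss by showing that $\hat M$ nearly equals the solution of a rank-$r$ nonconvex problem. Fan, Ge and Hou (2025) carried this approach to a logistic network model with covariates, and put forward its extension to all convex losses. Two obstacles stand in the way.

First, beyond the squared loss the convex and nonconvex solutions may differ, and Fan, Ge and Hou need a special assumption on the inverse Hessian to exclude this. Second, the analysis rests on the empirical Hessian. For the check loss or the absolute deviation this Hessian vanishes wherever it exists, so the usual reason why deleting one row barely moves the solution is absent.

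We remove both obstacles. Our contributions are as follows.

1. **A general theorem.** For bounded rank and incoherence, and a loss that may be nonsmooth, we prove
$$\|\hat M-M^*\|_\infty\lesssim\sqrt{\frac{\log n}{np}}\qquad\text{whenever } np\gtrsim\log n.$$
The rate and the sampling threshold are both of optimal order. We need no bridging assumption, signal strength condition or bound on the condition number. We also find the worst-case dependence of the error on the rank, and show that $\hat M$ has rank $O(r)$.

2. **Robust estimation.** The theorem applies to the unsmoothed check loss and to principal component pursuit. To our knowledge, these are the first optimal entrywise bounds for either program under dense noise.

3. **A stability argument without curvature.** We imitate the effect of one row by planting a few observations in the other rows. The planted observations are hard to tell from genuine ones, so they cannot be overfitted. This limits the extent to which any one row can be overfitted.

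### 1.1 Related work

**Smooth losses.** Entrywise bounds for convex relaxation appear in Chen et al. (2020, 2021) and Fan, Ge and Hou (2025). For nonconvex methods, Wang and Fan (2022) treat the Huber loss, Huang and Gu (2026) treat exponential families, and Cui and Xu (2026) treat general smooth losses. These analyses use empirical curvature and need the smallest nonzero singular value to dominate the noise. We borrow the leave-one-out principle from this literature; see also El Karoui et al. (2013) and Abbe et al. (2020).

**Nonsmooth losses.** Elsener and van de Geer (2018), Alquier, Cottet and Lecué (2019) and Feng (2019) bound the error in averaged norms. Our Lemma 1 is a standard argument of that kind. Wang, Su and Zhang (2022) reach uniform rates in panel quantile regression by adding sample splitting and refitting steps.

Principal component pursuit is due to Candès et al. (2011) and Chandrasekaran et al. (2011), who proved exact recovery without dense noise. With dense noise, the closest result is that of Chen et al. (2021), for a variant with an added quadratic term. For bounded rank, incoherence and condition number, it needs sub-Gaussian noise, a strong signal, $np\gtrsim\log^6n$ and an outlier fraction $O(1/\log n)$.

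**Notation.** We write $\|A\|$, $\|A\|_F$, $\|A\|_*$ and $\|A\|_\infty$ for the spectral, Frobenius, nuclear and entrywise maximum norms. The $j$-th row of $A$ is $A_j$, and $\|A\|_{2,\infty}=\max_j\|A_j\|$. The standard basis vectors are $\mathbf e_j$. For an orthogonal projection $Q$, let $Q^\perp=I-Q$. Constants denoted by $C$ or hidden in $\lesssim$ and $O(\cdot)$ depend only on the constant $c_0$ of Section 3.1.

## 2 Problem Setup

Let $M^*$ be a symmetric $n\times n$ matrix, $n\ge2$. Each unordered pair $e=\{i,j\}$ with $i\ne j$ carries a random convex function $f_e:\mathbb R\to\mathbb R$. These functions are independent, and their laws may differ. An unobserved entry has $f_e=0$. We study

$$\hat M\in\arg\min_{M=M^\top}\ \sum_e f_e(M_e)+\lambda\|M\|_*.\tag{1}$$

Define the centered loss

$$\ell_e(t)=f_e(M^*_e+t)-f_e(M^*_e).$$

Let $b_e$ be its Lipschitz constant on $[-1,1]$. The *score* $\psi_e$ is its right derivative at $0$. Rectangular matrices are covered by Remark 2.

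## 3 Main Results

We state the assumptions in Section 3.1, the estimation guarantees in Section 3.2, and their consequences for specific models in Section 3.3.

### 3.1 Assumptions

Fix $c_0\in(0,1/2]$. The parameters $p\in(0,1]$, $B\ge1$, $\mu$ and $r\ge1$ may depend on $n$.

**Assumption 1 (Incoherence).** There is an orthogonal projection $P$ of rank $r$ with $PM^*=M^*$ and $\max_iP_{ii}\le\mu r/n$.

This is our only condition on $M^*$.

**Assumption 2 (Scale).** For every $e$, $b_e\le B$ almost surely and $\mathbb E(b_e+b_e^2)\le p/c_0$.

**Assumption 3 (Growth in expectation).** For every $e$ and $|t|\le1$,
$$c_0pt^2\le\mathbb E\ell_e(t)\le pt^2/c_0.$$

Here $p$ is the sampling rate or the edge density. Sampling probabilities may be unknown and may vary by constant factors.

**Assumption 4 (Curvature or noise).** Every pair $e$ satisfies at least one of the following.

- (a) Almost surely, $\ell_e(t)-c_0pt^2$ is convex on $[-1,1]$.
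- (b) $\mathbb P(\psi_e\ge c_0)\ge c_0p$ and $\mathbb P(\psi_e\le-c_0)\ge c_0p$.

Alternative (b) says only that an observed score has a fair chance of taking either sign. It permits piecewise linear losses.

### 3.2 Estimation results

**Theorem 1.** There are $C_1,C_2,c_1>0$, depending only on $c_0$, with the following property. Suppose Assumptions 1–4 hold, and

$$\lambda\ge C_1B\sqrt{np},\qquad \delta:=\frac{\mu r^2\lambda}{np}+\frac{\log n}{\lambda}\le\frac{c_1}{B\mu r}.\tag{2}$$

With probability at least $1-n^{-10}$, problem (1) has a minimizer, and every minimizer satisfies

$$\|\hat M-M^*\|_\infty\le C_2\delta,\qquad\|\hat M-M^*\|_{2,\infty}\le C_2\sqrt{\lambda\delta/p},$$

$$\|\hat M-M^*\|_F\le C_2\sqrt r\,\lambda/p,\qquad\operatorname{rank}(\hat M)\le C_2r.$$

**Remark 1.** Let $B\asymp1$ and $\lambda=C\sqrt{np\log n}$. If $np\ge C'\mu^4r^6\log n$, then

$$\|\hat M-M^*\|_\infty\lesssim\mu r^2\sqrt{\frac{\log n}{np}}.$$

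The order $np\gtrsim\log n$ is necessary under random sampling, since otherwise some rows contain no data. We have not optimized the powers of $\mu$ and $r$ in the sampling condition.

**Remark 2 (Rectangular matrices).** Theorem 1 also holds for $n_1\times n_2$ matrices with independent losses on all entries. Embed $M$ as $\begin{pmatrix}0&M\\M^\top&0\end{pmatrix}$, halve $\lambda$, and give the pairs inside the diagonal blocks the loss $c_0pt^2$. Deleting the diagonal blocks increases neither the loss nor the nuclear norm, so every rectangular minimizer yields a symmetric one. If $n_1\asymp n_2$, the rank and the usual incoherence parameter change by constant factors.

The rank bound also gives a bridge to nonconvex optimization. With at least $C_2r$ columns and the penalty $\frac\lambda2(\|X\|_F^2+\|Y\|_F^2)$, the global minimizers $XY^\top$ of the factored problem are exactly the convex minimizers.

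The factor $r^2$ is a real feature of the estimator, even without noise.

**Proposition 1.** Let $r-1\ge2^{13}$ be a power of two. For arbitrarily large $n$ and every $\lambda>0$, there are an $n\times n$ matrix $M^*$ of rank $r$ with $\mu\le2$ and weights $w_{ij}\in[1/3,3]$ such that the minimizer of
$$\tfrac12\sum_{i,j}w_{ij}(M_{ij}-M^*_{ij})^2+\lambda\|M\|_*$$
satisfies $\|\hat M-M^*\|_\infty\ge r^2\lambda/(300n)$.

### 3.3 Robust estimation and network results

**Corollary 1 (Quantile matrix completion).** Fix $\tau,c\in(0,1)$. Let $M^*\in\mathbb R^{n\times n}$ have rank $r$, with row and column spaces that are $\mu$-incoherent. Observe $Y_{ij}=M^*_{ij}+E_{ij}$ with probability $p_{ij}\in[cp,p]$, where all errors and sampling indicators are independent. Suppose that $\mathbb P(E_{ij}\le0)=\tau$, and that on $[-\sigma,\sigma]$ each $E_{ij}$ has a density between $c/\sigma$ and $1/(c\sigma)$. Let $\hat M$ minimize

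$$\sum_{(i,j)\text{ observed}}(Y_{ij}-M_{ij})\big(\tau-\mathbf 1\{Y_{ij}<M_{ij}\}\big)+C\sqrt{np\log n}\,\|M\|_*.$$

If $np\ge C'\mu^4r^6\log n$, then with probability at least $1-n^{-10}$,

$$\|\hat M-M^*\|_\infty\le C''\sigma\mu r^2\sqrt{\frac{\log n}{np}}.$$

The constants depend only on $\tau$ and $c$. For bounded $\mu$ and $r$ this rate is minimax optimal, already for Gaussian errors and rank one.

For $\tau=1/2$ this program is principal component pursuit. The hypothesis holds for Cauchy noise. It also holds for $N(0,\sigma^2)$ noise plus independent symmetric outliers of arbitrary size, occurring with any fixed probability below one. The tuning does not involve $\sigma$.

Theorem 1 covers smooth losses too. For logistic or probit one-bit completion with $\|M^*\|_\infty=O(1)$, alternative (b) applies. For a sparse network with edge log-odds $\log p+M^*_{ij}$ and $\|M^*\|_\infty=O(1)$, the loss $\log(1+p\exp(x))-A_{ij}x$ satisfies alternative (a). For any admissible loss, covariates can be projected out afterwards.

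**Corollary 2 (Covariate adjustment).** Suppose $M^*=ZH^*Z^\top+\Gamma^*$ and $P_Z\Gamma^*=0$, where $P_Z$ projects onto the columns of $Z$. Suppose the range of $P$ contains these columns, and put $\hat\Gamma=P_Z^\perp\hat MP_Z^\perp$. On the event of Theorem 1, $\|\hat\Gamma-\Gamma^*\|_\infty\lesssim\delta$.

If the smallest nonzero singular value of $\Gamma^*$ satisfies $\sigma_{\min}\ge C\sqrt r\lambda/p$, then the matrices $\hat U,U^*$ of the $\operatorname{rank}(\Gamma^*)$ leading eigenvectors of $\hat\Gamma,\Gamma^*$ satisfy
$$\min_{O\text{ orthogonal}}\|\hat U-U^*O\|_{2,\infty}\lesssim\sqrt{\lambda\delta/p}\,/\sigma_{\min}.$$

Row-wise bounds of this type are the input to membership reconstruction in Fan, Ge and Hou (2025). Our estimator differs slightly from theirs, since it also penalizes the covariate part.

## 4 Proof Strategy and Key Innovations

### 4.1 Comparing objective values

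Let $F_i$ be the objective with the data in row $i$ replaced by a deterministic quadratic. We do not bound the distance between $\hat M$ and a minimizer of $F_i$. We show only that $\hat M$ minimizes $F_i$ up to an additive error $O(\lambda\delta)$.

This is enough. If a near-minimizer had a large error in row $i$, we could lower $F_i$ by replacing that row with its interpolation $\mathbf e_i^\top PM$ (Lemma 3). The argument never divides by a singular value of $M^*$.

### 4.2 Stability by planting

It remains to show that the near-minimizers of $F_i$ cannot fit the noise $\xi$ in row $i$. Their $i$-th error row is the sum of two parts. One part stays near a common subspace of dimension $O(r)$ (Lemma 2). The other is $a^\top(M-M^*)$ with $a=P\mathbf e_i$, and it records how the columns respond to $\xi$. This is where curvature is normally used.

Instead, we replace the observation at $(l,j)$, with probability of order $|a_l\xi_j|$, by a fresh one whose score has the sign of $a_l\xi_j$. On average this adds a large multiple of $\xi^\top(M-M^*)a$ to the objective. If near-minimizers could exploit that term, the minimum value would drop substantially.

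However, the modified data have nearly the law of the original data. Given the modified data, the planted observations therefore look like a small random subsample, and a random subsample is fitted no better than average. So the minimum drops very little (Lemma 5).

The argument is related in spirit to objective perturbation (Chaudhuri, Monteleoni and Sarwate, 2011), where added noise masks one data point, and to the planting method of Achlioptas and Coja-Oghlan (2008). Here the masking noise is already in the data, and the estimator is unchanged.

## References

- Abbe, E., Fan, J., Wang, K. and Zhong, Y. (2020). Entrywise eigenvector analysis of random matrices with low expected rank. *Ann. Statist.* 48.
- Achlioptas, D. and Coja-Oghlan, A. (2008). Algorithmic barriers from phase transitions. *FOCS*.
- Alquier, P., Cottet, V. and Lecué, G. (2019). Estimation bounds and sharp oracle inequalities of regularized procedures with Lipschitz loss functions. *Ann. Statist.* 47.
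- Bandeira, A. and van Handel, R. (2016). Sharp nonasymptotic bounds on the norm of random matrices with independent entries. *Ann. Probab.* 44.
- Candès, E., Li, X., Ma, Y. and Wright, J. (2011). Robust principal component analysis? *J. ACM* 58.
- Chandrasekaran, V., Sanghavi, S., Parrilo, P. and Willsky, A. (2011). Rank-sparsity incoherence for matrix decomposition. *SIAM J. Optim.* 21.
- Chaudhuri, K., Monteleoni, C. and Sarwate, A. (2011). Differentially private empirical risk minimization. *J. Mach. Learn. Res.* 12.
- Chen, Y., Chi, Y., Fan, J., Ma, C. and Yan, Y. (2020). Noisy matrix completion: understanding statistical guarantees for convex relaxation via nonconvex optimization. *SIAM J. Optim.* 30.
- Chen, Y., Fan, J., Ma, C. and Yan, Y. (2021). Bridging convex and nonconvex optimization in robust PCA: noise, outliers and missing data. *Ann. Statist.* 49.
- Cui, C. and Xu, G. (2026). Convexity in disguise: a theoretical framework for nonconvex low-rank matrix estimation. arXiv:2605.05446.
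- El Karoui, N., Bean, D., Bickel, P., Lim, C. and Yu, B. (2013). On robust regression with high-dimensional predictors. *PNAS* 110.
- Elsener, A. and van de Geer, S. (2018). Robust low-rank matrix estimation. *Ann. Statist.* 46.
- Fan, J., Ge, J. and Hou, J. (2025). Covariates-adjusted mixed-membership estimation: a novel network model with optimal guarantees. arXiv:2502.06671.
- Feng, J. (2019). Regularized quantile regression with interactive fixed effects. arXiv:1911.00166.
- Huang, C. and Gu, Y. (2026). From good starts to optimal inference: generalized latent factor models with missingness and implicit regularization. arXiv:2609.11740.
- Klein, T. and Rio, E. (2005). Concentration around the mean for maxima of empirical processes. *Ann. Probab.* 33.
- Ledoux, M. and Talagrand, M. (1991). *Probability in Banach Spaces*. Springer.
- Wang, B. and Fan, J. (2022). Robust matrix completion with heavy-tailed noise. arXiv:2206.04276.
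- Wang, Y., Su, L. and Zhang, Y. (2022). Low-rank panel quantile regression: estimation and inference. arXiv:2210.11062.

## A Preliminaries

**Scales.** Put

$$d=np,\quad m=\mu r,\quad\nu=m/n,\quad\mathcal T=r\lambda^2/p,\quad\mathcal E=\lambda\delta=\nu\mathcal T+\log n.$$

We choose large constants $C_1,\Lambda,A_0,A$ in this order, and then a small $c_1$. Constants written as $C$ do not depend on these choices. We write $o(1)$ for a quantity that becomes arbitrarily small as $c_1$ decreases. Set

$$\theta=A_0\mathcal E,\qquad\rho=A\delta.$$

Since $\delta\ge\log n/\lambda$ and $\delta^2\ge m\log n/d$, condition (2) gives

$$Bm\rho=o(1),\qquad B^2m^2\log n=o(d),\qquad B\log n=o(\lambda).\tag{3}$$

In particular $n\ge d$ is large and $\nu=o(1)$. We also have $r\le m$, $\mathcal T\ge n$, $\mathcal E\ge m+\log n$, $\theta\le\mathcal T$ and $\nu r\lambda/p\le\delta$.

**Extending the losses.** Outside $[-1,1]$, replace $\ell_e$ by its linear continuation, so that it is convex and $b_e$-Lipschitz on $\mathbb R$. We return to the original losses in Section F.1. Convexity gives $\ell_e(t)\ge\psi_et$, so Assumption 3 forces $\mathbb E\psi_e=0$. With Assumption 2, this yields $0\le\mathbb E\ell_e(t)\le pt^2/c_0$ for all $t$.

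**Lifting.** We use the semidefinite representation of the nuclear norm. For a pair $W=(W_+,W_-)$ of positive semidefinite matrices, let

$$X=[W_+^{1/2},W_-^{1/2}],\quad J=\operatorname{diag}(I,-I),\quad M=W_+-W_-=XJX^\top,\quad\Delta=M-M^*.$$

Let $L_0(\Delta)=\sum_e\ell_e(\Delta_e)$. For $1\le i\le n$, obtain $L_i$ by replacing $\ell_{ij}(t)$ with $c_0pt^2$ for all $j\neq i$. Define the convex functions

$$F_i(W)=L_i(\Delta)+\lambda\operatorname{tr}(W_++W_-)-\lambda\|M^*\|_*,\qquad0\le i\le n.$$

For fixed $M$, the smallest trace is $\|M\|_*$, attained at the positive and negative parts of $M$. Thus minimizing $F_0$ amounts to solving (1) with the extended losses. Let $W^*$ consist of the positive and negative parts of $M^*$. Then $F_i(W^*)=0$.

Let $u_1,\dots,u_r$ be orthonormal eigenvectors of $M^*$ spanning the range of $P$. Let $S=\sum_h\pm u_hu_h^\top$, with the signs of the eigenvalues and $+$ for a zero eigenvalue. Expanding the square gives

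$$g(W):=\|X\|_F^2-\langle S,M\rangle=\|P^\perp X\|_F^2+\tfrac12\|PX-SXJ\|_F^2.\tag{4}$$

We have $\langle S,M^*\rangle=\|M^*\|_*$ and $\Delta=P\Delta+P^\perp\Delta P+P^\perp XJX^\top P^\perp$. Hence

$$F_i(W)=L_i(\Delta)+\lambda\langle S,\Delta\rangle+\lambda g(W),\qquad\|\Delta\|_*\le2\sqrt r\|\Delta\|_F+g(W).\tag{5}$$

**Localization.** Let $\mathcal C=\mathcal C(\rho)$ be the set of $W$ with

$$\|\Delta P\|_{2,\infty}\le\rho/\sqrt\nu,\qquad\|P\Delta P\|\le\rho/\nu,\qquad\|P^\perp X\|^2_{2,\infty}\le\rho.\tag{6}$$

The last condition bounds the diagonal of $P^\perp(W_++W_-)P^\perp$. So $\mathcal C$ is closed and convex, and it contains $W^*$. On $\mathcal C$, all entries of $P\Delta$, $P\Delta P$ and $P^\perp\Delta P^\perp$ are at most $\rho$ in modulus. Therefore

$$\|P\Delta P^\perp\|_\infty\le2\rho,\qquad\|\Delta P^\perp\|_\infty\le3\rho,\qquad\|\Delta\|_\infty\le4\rho.\tag{7}$$

## B Local geometry

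Write $\operatorname{ex}_i(W)=F_i(W)-\inf_{\mathcal C}F_i$. For each $0\le i\le n$ there is an event $\Omega_i$, determined by $L_i$ and of probability at least $1-n^{-20}$, on which the next three lemmas hold.

**Lemma 1.** For $R=C\sqrt r\lambda/p$, every $W\in\mathcal C$ with $F_i(W)\le\mathcal T$ lies in the deterministic compact set
$$\mathcal D=\{W\in\mathcal C:\ \|\Delta\|_F\le R,\ g(W)\le\sqrt rR\}.$$
Moreover $-C\mathcal T\le\min_{\mathcal C}F_i\le0$.

**Lemma 2.** There is a deterministic $k\le Cr$ such that every $W\in\mathcal C$ admits an orthogonal projection $Q$ of rank at most $k$ with $\|Q^\perp X\|_F^2\le2\operatorname{ex}_i(W)/\lambda$.

**Lemma 3.** If $i\ge1$, $W\in\mathcal C$ and $\operatorname{ex}_i(W)\le\mathcal T$, then
$$p\|\Delta_i\|^2+\lambda\|(P^\perp X)_i\|^2\lesssim\operatorname{ex}_i(W)+\mathcal E.$$

The proofs are in Appendix D.

## C Properties of the near-minimizers

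Fix $i\ge1$. On $\Omega_i$, let $W^0$ minimize $F_i$ over $\mathcal C$, with error matrix $\Delta^0$, and let

$$\mathcal K=\{W\in\mathcal C:\operatorname{ex}_i(W)\le\theta\}.$$

This is a compact convex subset of $\mathcal D$. Let $\xi_i=0$ and $\xi_j=\varepsilon_jb_{ij}$ for $j\ne i$, with independent uniform signs $\varepsilon_j$. The vector $\xi$ is independent of $L_i$, and $\mathbb E_\xi$ denotes expectation given $L_i$.

Let $\mathcal A=\{P\mathbf e_i,\sqrt\nu u_1,\dots,\sqrt\nu u_r\}$. Every $a\in\mathcal A$ has $\|a\|\le\sqrt\nu$ and $\|a\|_\infty\le\nu$. Define

$$\omega=\max_{a\in\mathcal A}\mathbb E_\xi\sup_{\mathcal K}\xi^\top\Delta a,\qquad\chi=\nu\,\mathbb E_\xi\sup_{\mathcal K}\sum_j|\xi_j|\|\Delta_j\|^2.$$

**Lemma 4.** On $\Omega_i$, we have $\chi\le C\mathcal E+o(1)(\omega+\theta)$.

**Lemma 5 (Planting).** On $\Omega_i$, apart from an event of probability at most $(r+1)n^{-20}$ determined by $L_i$,
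$$\omega\le\theta/\Lambda+C\big(\chi+\sqrt{m\theta}+\Lambda\mathcal E\big).$$

**Proposition 2.** On the event of Lemma 5, we have $\mathbb E_\xi\sup_{\mathcal K}\xi^\top\Delta\mathbf e_i\le\theta/16$.

The proofs are in Appendix E.

## D Proofs of Section B

Let $s_*=C_3r\lambda/p$, where $C_3$ depends only on $c_0$ and is fixed in Section D.2. Define

$$\Omega_i=\Big\{\sup_{\|\Delta\|_*\le s_*}|L_i(\Delta)-\mathbb EL_i(\Delta)|\le\mathcal T\Big\}.$$

Apply Lemma 7 with all three radii equal to $s_*$ and $z=20\log n$. It bounds the supremum by $Cs_*(\sqrt d+B\log n)$. By (2) and (3) this is at most $\mathcal T$ when $C_1$ is large. So $\mathbb P(\Omega_i)\ge1-n^{-20}$.

### D.1 Proof of Lemma 1

First suppose also that $\|\Delta\|_*\le s_*$. By (7), the diagonal satisfies $p\sum_j\Delta_{jj}^2\le16d\rho^2\le\mathcal T$. Assumption 3 and (5) then give

$$\tfrac12c_0p\|\Delta\|_F^2-\lambda\sqrt r\|\Delta\|_F+\lambda g(W)\le F_i(W)+2\mathcal T\le3\mathcal T.$$

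This implies $W\in\mathcal D$ and $F_i(W)\ge-C\mathcal T$, with constants independent of $C_3$. By (5), $\|\Delta\|_*\le3\sqrt rR$.

We will take $s_*\ge4\sqrt rR$. Suppose some $W\in\mathcal C$ had $F_i(W)\le\mathcal T$ and $\|\Delta\|_*>s_*$. The segment from $W^*$ to $W$ would contain a point with $F_i\le\mathcal T$ and $\|\Delta\|_*=s_*$, which contradicts the bound just proved. ∎

### D.2 Proof of Lemma 2

Let $W^0$ minimize $F_i$ on $\mathcal C$. By first-order optimality, there is a symmetric $\Psi\in\partial L_i(\Delta^0)$ such that $W^0$ minimizes the linear function

$$\mathcal L(W)=\langle\Psi,W_+-W_-\rangle+\lambda\operatorname{tr}(W_++W_-)$$

on $\mathcal C$. By convexity, $\operatorname{ex}_i(W)\ge\mathcal L(W)-\mathcal L(W^0)$.

*The subgradient has few large eigenvalues.* Suppose $\Psi$ has at least $k_0$ eigenvalues of modulus above $\lambda/2$. Let $N$ be the sum of $k_0$ corresponding rank-one projections, each multiplied by the sign of its eigenvalue. Put $\beta=c_0\lambda/(4p)$. If $s_*\ge4\sqrt rR+\beta k_0$, then on $\Omega_i$,

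$$\tfrac12\beta k_0\lambda\le\langle\Psi,\beta N\rangle\le L_i(\Delta^0+\beta N)-L_i(\Delta^0)\le\frac p{c_0}(R^2+\beta^2k_0)+2\mathcal T.$$

Hence $k_0\le C_4r$, with $C_4$ independent of $C_3$. Take $k_0=\lfloor C_4r\rfloor+1$, and choose $C_3$ so that $s_*\ge4\sqrt rR+\beta k_0$. Then $\Psi$ has fewer than $k_0$ such eigenvalues.

*Removing the tail.* Let $\mathcal V$ be spanned by their eigenvectors and the range of $P$. Given $W\in\mathcal C$, let $Q_\pm$ project onto $W_\pm^{1/2}\mathcal V$, and set

$$W'_\pm=W_\pm^{1/2}Q_\pm W_\pm^{1/2},\qquad W''_\pm=W_\pm-W'_\pm.$$

These matrices are positive semidefinite, and $W''_\pm$ vanishes on $\mathcal V$. Passing from $W$ to $W'$ leaves $\Delta P$ unchanged and does not increase the diagonal of $P^\perp(W_++W_-)P^\perp$. So $W'\in\mathcal C$, and

$$\operatorname{ex}_i(W)\ge\mathcal L(W)-\mathcal L(W')=\mathcal L(W'')\ge\tfrac\lambda2\operatorname{tr}(W''_++W''_-).$$

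Let $Q$ project onto the range of $W'_++W'_-$. Its rank is at most $k:=2(r+k_0)$, and $\|Q^\perp X\|_F^2\le\operatorname{tr}(W''_++W''_-)$. ∎

### D.3 Proof of Lemma 3

By Lemma 1, $W\in\mathcal D$. Put

$$a=P\mathbf e_i,\qquad u=P^\perp\mathbf e_i,\qquad x=X^\top u,\qquad V=I-\mathbf e_iu^\top.$$

The matrix $V$ is the identity with row $i$ replaced by $a^\top$. Let $\tilde W_\pm=VW_\pm V^\top$. Since $M^*u=0$, its error matrix is $\tilde\Delta=V\Delta V^\top$.

*The point $\tilde W$ is nearly feasible.* We check the three constraints in (6).

1. We have $\tilde\Delta P=V\Delta P-(V\Delta u)a^\top$. By (6), the rows of $V\Delta P$ have norm at most $\rho/\sqrt\nu$. By (7), $\|V\Delta u\|_\infty\le3\rho$. So $\|\tilde\Delta P\|_{2,\infty}\le(1+3\nu)\rho/\sqrt\nu$.
2. We have $P\tilde\Delta P=(P-au^\top)\Delta(P-ua^\top)$, with $\|P\Delta u\|\le2\rho/\sqrt\nu$ and $|u^\top\Delta u|\le\rho$. So $\|P\tilde\Delta P\|\le(1+5\nu)\rho/\nu$.
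3. We have $P^\perp VX=P^\perp X-ux^\top$. Its $i$-th row is $P_{ii}x^\top$, and $|u_l|\le\nu$ for $l\neq i$. So its rows have norm at most $(1+\nu)\sqrt\rho$.

Thus $\tilde W\in\mathcal C((1+5\nu)\rho)$, and $W^*+(\tilde W-W^*)/(1+5\nu)\in\mathcal C$. Convexity, $F_i(W^*)=0$ and Lemma 1 give

$$F_i(\tilde W)\ge(1+5\nu)\min_{\mathcal C}F_i\ge\min_{\mathcal C}F_i-C\mathcal E.\tag{8}$$

*Comparing the objectives.* Only row and column $i$ change, and $\tilde\Delta_{ij}=(\Delta a)_j$ for $j\ne i$. Hence

$$L_i(\Delta)-L_i(\tilde\Delta)\ge c_0p\big(\|\Delta_i\|^2-16\rho^2-\nu R^2\big).$$

The trace decreases by $\|x\|^2+2\langle x,X^\top a\rangle$. By (4), $X^\top a=JX^\top Sa+y$ with $\|y\|^2\le2\nu g(W)$. Also

$$|\langle x,JX^\top Sa\rangle|=|u^\top\Delta Sa|\le\sqrt\nu\|\Delta_i\|+\nu R.$$

So the trace decreases by at least $\frac12\|x\|^2-4\nu g(W)-2\sqrt\nu\|\Delta_i\|-2\nu R$. Each of $p\rho^2$, $p\nu R^2$, $\lambda\nu g(W)$, $\lambda\nu R$ and $\lambda^2\nu/p$ is $O(\mathcal E)$. Therefore

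$$F_i(W)-F_i(\tilde W)\ge\tfrac12c_0p\|\Delta_i\|^2+\tfrac12\lambda\|x\|^2-C\mathcal E.$$

Combining this with (8) proves the lemma. ∎

## E Proofs of Section C

We will use one observation twice. Let $W(\xi)\in\mathcal K$ be any measurable selection, with factor $X(\xi)$. Its mean $\mathbb E_\xi W(\xi)$ lies in $\mathcal K$, and $\|Q^\perp X\|_F^2$ is linear in $W$. Lemma 2, applied to the mean, gives a projection $Q$ of rank at most $k$ that *does not depend on $\xi$* and satisfies

$$\mathbb E_\xi\|Q^\perp X(\xi)\|_F^2\le2\theta/\lambda.\tag{9}$$

### E.1 Proof of Lemma 4

Let $N=\Delta P^\perp=XJX^\top P^\perp$. Then $\|\Delta_j\|^2=\sum_{h\le r}(\Delta u_h)_j^2+\|N_j\|^2$, and we treat the two terms separately.

*The first term.* Replacing $|\xi_j|$ by its mean gives a contribution to $\chi$ of at most $C\nu pR^2\lesssim\mathcal E$. By (6), $|(\Delta u_h)_j|\le\rho/\sqrt\nu$. So Lemma 6(i) gives

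$$\nu\,\mathbb E_\xi\sup_{\mathcal K}\sum_j(|\xi_j|-\mathbb E|\xi_j|)(\Delta u_h)_j^2\le4\rho\sqrt\nu\,\mathbb E_\xi\sup_{\mathcal K}\xi^\top\Delta u_h\le4\rho\omega.$$

Summing over $h$ gives $4r\rho\omega=o(1)\omega$.

*The second term.* Let $W(\xi)$ maximize $\sum_j|\xi_j|\|N_j\|^2$, and take $Q$ from (9). On $\mathcal D$ we have $\|N_j\|\le\sqrt\nu R+\sqrt{\rho g(W)}$, so $\nu\|N_j\|^2\lesssim\rho^2$. At most $k^2/p$ indices have $Q_{jj}>p/k$. Together they contribute $O(k^2\rho^2)=o(1)$.

Let $\mathcal J$ be the set of the other indices, and let $\Sigma=\sum_{j\in\mathcal J}|\xi_j|Q\mathbf e_j\mathbf e_j^\top Q$. Then

$$\|\mathbb E_\xi\Sigma\|\lesssim p,\qquad\mathbb E_\xi\|\Sigma-\mathbb E_\xi\Sigma\|_F^2\lesssim p\sum_{j\in\mathcal J}Q_{jj}^2\le p^2,$$

so $\mathbb E_\xi\|\Sigma\|\lesssim p$. Writing $N=QN+Q^\perp N$, we get

$$\sum_{j\in\mathcal J}|\xi_j|\|N_j\|^2\le2\|\Sigma\|R^2+2B\,g(W)\|Q^\perp X\|_F^2.$$

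By (9) and (3), this contributes at most $C\mathcal E+C\theta Bmr/d=C\mathcal E+o(\theta)$. ∎

### E.2 Proof of Lemma 5

Fix $a\in\mathcal A$ and write $\xi^\top\Delta a=\sum_{l,j}a_l\xi_j\Delta_{lj}$.

**Step 1: two easy parts.** The terms with $l\in\{i,j\}$ total at most $8\nu\rho\|\xi\|_1$, which has mean $O(m\rho)=o(1)$.

Next consider the pairs that avoid $i$ and satisfy Assumption 4(a). On $\mathcal K$, strong convexity gives $c_0p\sum(\Delta_e-\Delta_e^0)^2\le\theta$, where the sum runs over these pairs. Their contribution at $\Delta^0$ has mean zero. By Cauchy–Schwarz, their expected supremum is $O(\sqrt{\nu d}\sqrt{\theta/p})=O(\sqrt{m\theta})$.

Let $\mathcal N$ be the set of remaining ordered pairs $(l,j)$, with $i,l,j$ distinct. They satisfy Assumption 4(b). Below, $e$ denotes $\{l,j\}$.

**Step 2: planting.** Let $\pi_e$ be the law of $\ell_e$. Define

$$h_e^\pm=\frac{\mathbf 1\{\pm\psi_e\ge c_0\}}{\mathbb P(\pm\psi_e\ge c_0)}\le\frac1{c_0p},\qquad v_e^\pm=\pm\mathbb E[h_e^\pm\psi_e]\ge c_0.$$

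The variable $\ell_e(t)-\psi_et$ is nonnegative with mean $O(pt^2)$. Hence

$$\mathbb E[h_e^\pm\ell_e(t)]=\pm v_e^\pm t+O(t^2).\tag{10}$$

For $(l,j)\in\mathcal N$, with the convention $\operatorname{sign}(0)=1$, set

$$s_{lj}=\varepsilon_j\operatorname{sign}(a_l),\qquad q_{lj}=\Lambda|a_l\xi_j|/v_e^{s_{lj}}.$$

Note that $q_{lj}\lesssim\Lambda\nu|\xi_j|\le\Lambda B\nu=o(p)$.

Given $\xi$, define new losses $\ell'_e$ independently. With probability $q_{lj}$, draw $\ell'_e$ afresh from $h_e^{s_{lj}}\pi_e$. With probability $q_{jl}$, draw it afresh from $h_e^{s_{jl}}\pi_e$. Otherwise keep $\ell'_e=\ell_e$. Let $\Pi$ be the set of replaced pairs. The symbols $\ell$ and $\ell'$ denote the collections of losses on all pairs avoiding $i$.

Let $\Phi(\ell)=\min_{\mathcal D}F_i$, viewed as a function of the losses. Let $\Delta'$ be the error matrix of a minimizer for $\ell'$, chosen measurably as a function of $\ell'$ alone. Evaluating the original objective there gives

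$$\Phi(\ell)\le\Phi(\ell')+G,\qquad G:=\sum_{e\in\Pi}(\ell_e-\ell'_e)(\Delta'_e).$$

On the other hand, (10) and $\mathbb E\ell_e\ge0$ show that for every $W\in\mathcal D$,

$$\mathbb E[\Phi(\ell')\mid\ell,\xi]\le F_i(W)+\Lambda\sum_{\mathcal N}a_l\xi_j\Delta_{lj}+C\sum_{\mathcal N}q_{lj}\Delta_{lj}^2+D,$$

where $D=\sup_{\mathcal D}\big|\sum_{\mathcal N}q_{lj}(\ell_e-\mathbb E\ell_e)(\Delta_e)\big|$.

On $\Omega_i$, every $W\in\mathcal K$ has $F_i(W)\le\Phi(\ell)+\theta$. Combine these three inequalities, take the supremum over $\mathcal K$, and average over $\xi$. Since $\xi$ and $-\xi$ have the same law,

$$\mathbb E_\xi\sup_{\mathcal K}\sum_{\mathcal N}a_l\xi_j\Delta_{lj}\le\frac\theta\Lambda+C\chi+\frac1\Lambda\mathbb E[D+G\mid\ell].\tag{11}$$

Given $\xi$, apply (15) of Lemma 7 to the functions $(q_{lj}+q_{jl})\ell_e/(\Lambda B\nu)$. This gives $\mathbb P(D>C\Lambda\mathcal E)\le\exp(-4n)$. In Steps 3 and 4 we prove, without conditioning on $\Omega_i$, that

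$$\mathbb P(G>C\Lambda^2\mathcal E)\le n^{-30}.\tag{12}$$

Both $D$ and $|G|$ are at most $n^2$, by (3) and (7). Thus $\mathbb E(D+G-C\Lambda^2\mathcal E)_+\le4n^{-28}$. By Markov's inequality, $\mathbb E[D+G\mid\ell]\lesssim\Lambda^2\mathcal E$ with probability at least $1-n^{-20}$. Together with (11), Step 1 and a union bound over $\mathcal A$, this proves the lemma.

**Step 3: change of measure.** From now on, $h_e^\pm$ and the Lipschitz constant $b'_e$ are evaluated at $\ell'_e$. Put

$$w_e=q_{lj}h_e^{s_{lj}}+q_{jl}h_e^{s_{jl}},\qquad\eta_e=1-q_{lj}-q_{jl}+w_e.$$

Given $\xi$, the losses $\ell'_e$ are independent with laws $\eta_e\pi_e$, and $|\eta_e-1|\lesssim\Lambda Bm/d=o(1)$.

Define $\mathbb Q$ by $d\mathbb P/d\mathbb Q=\prod_e\eta_e$. Under $\mathbb Q$, the vector $\xi$ keeps its law, while $\ell'$ is independent of $\xi$ and has the law of the original losses. Conditional laws given $(\xi,\ell')$ are the same under $\mathbb P$ and $\mathbb Q$.

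Let $\Xi=\{\|\xi\|_1+\|\xi\|^2\le Cd\}$. Bernstein's inequality gives $\mathbb P(\Xi^c)\le2\exp(-d/B^2)$. Under $\mathbb Q$ and given $\xi$, the $\eta_e$ are independent with mean one. On $\Xi$, their variances sum to at most
$$C\sum_{\mathcal N}q_{lj}^2/p\lesssim\Lambda^2\nu d/p=\Lambda^2m.$$
By Cauchy–Schwarz, every event $\mathcal F$ therefore satisfies

$$\mathbb P(\mathcal F\cap\Xi)\le\exp(C_5\Lambda^2m)\,\mathbb Q(\mathcal F\cap\Xi)^{1/2}.\tag{13}$$

**Step 4: the gain under $\mathbb Q$.** Given $(\xi,\ell')$, the events $\{e\in\Pi\}$ are independent with probabilities $w_e/\eta_e$. Given also $\Pi$, the discarded losses are independent with laws $\pi_e$. For $|t|\le4\rho$, define

$$\kappa_e(t)=\exp(-\ell'_e(t))\,\mathbb E\exp(\ell_e(t))-1.$$

Then

$$\mathbb E_{\mathbb Q}[\exp(G)\mid\xi,\ell']=\prod_e\Big(1+\frac{w_e}{\eta_e}\kappa_e(\Delta'_e)\Big)\le\exp\Big(\sum_e\frac{w_e}{\eta_e}\kappa_e(\Delta'_e)\Big).\tag{14}$$

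Since $B\rho=o(1)$, the function $\kappa_e$ is $C(b'_e+p)$-Lipschitz. It vanishes at $0$. If $h_e^\pm\neq0$, then $b'_e\ge c_0$, so its Lipschitz constant is $O(b'_e)$. Taylor's formula, (10) and $\mathbb E_{\mathbb Q}[h_e^\pm b_e'^2]\lesssim1$ give

$$\mathbb E_{\mathbb Q}[h_e^\pm\kappa_e(t)]=\mp v_e^\pm t+O(t^2).$$

We now group the terms by column. With $s=\pm\operatorname{sign}(a_l)$, define

$$Y_j^\pm(\Delta)=\Lambda\sum_{l:(l,j)\in\mathcal N}\frac{|a_l|}{v_e^s}\,h_e^s\,\kappa_e(\Delta_e).$$

These functions depend on $\ell'$ and not on $\xi$, and
$$\sum_ew_e\kappa_e(\Delta_e)=\sum_j|\xi_j|Y_j^{\varepsilon_j}(\Delta).$$
For fixed $\Delta$, their means under $\mathbb Q$ are

$$\bar Y_j^\pm(\Delta)=\mp\Lambda\sum_{l:(l,j)\in\mathcal N}a_l\Delta_{lj}+O\Big(\Lambda\sum_l|a_l|\Delta_{lj}^2\Big).$$

Hence $|\bar Y_j^++\bar Y_j^-|\lesssim\Lambda\nu\|\Delta_j\|^2$ and $|\bar Y_j^\pm|\lesssim\Lambda\sqrt\nu\|\Delta_j\|$.

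Let $\mathcal H$ be the event, determined by $\ell'$, that

$$\max_j\sum_lb'_{lj}\le Cd\qquad\text{and}\qquad\sup_{\mathcal D}\ p\sum_{j,\pm}|Y_j^\pm-\bar Y_j^\pm|\le C\Lambda\mathcal E.$$

Under $\mathbb Q$, the first condition fails with probability at most $n\exp(-d/B)$, by Bernstein's inequality. For the second, fix signs $\iota_j\in\{-1,1\}$. The expression $\frac p{\Lambda\nu}\sum_j\iota_jY_j^\pm(\Delta)$ is a sum over $e$ of independent $O(b'_e)$-Lipschitz functions of $\Delta_e$. Applying (15) and a union bound over the signs, we get

$$\mathbb Q(\mathcal H^c)\le n\exp(-d/B)+2^{n+1}\exp(-4n).$$

On $\mathcal H$, the absolute values of the summands of $Y_j^\pm$ add up to at most $C\Lambda\nu\rho d/p=C\Lambda m\rho=o(1/B)$. The same bound holds for $|\bar Y_j^\pm|$. This has two consequences.

First, on $\mathcal H\cap\Xi$, replacing each $\eta_e$ by $1$ changes the exponent in (14) by at most $C\Lambda(Bm/d)\cdot d\cdot o(1/B)\le\mathcal E$.

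Second, we may use $\exp(y)\le1+y+y^2$ for $|y|\le1$. Since $\xi$ is independent of $\ell'$ under $\mathbb Q$, on $\mathcal H$ we obtain

$$\begin{aligned}\log\mathbb E_{\mathbb Q}\Big[\exp\Big(\sum_j|\xi_j|Y_j^{\varepsilon_j}\Big)\,\Big|\,\ell'\Big]&\lesssim p\sum_j\Big(|Y_j^++Y_j^-|+(Y_j^+)^2+(Y_j^-)^2\Big)\\&\lesssim\Lambda^2\nu pR^2+p\sum_{j,\pm}|Y_j^\pm-\bar Y_j^\pm|\ \lesssim\ \Lambda^2\mathcal E,\end{aligned}$$

where all functions are evaluated at $\Delta'$.

Therefore $\mathbb E_{\mathbb Q}[\exp(G)\mathbf 1_{\mathcal H\cap\Xi}]\le\exp(C\Lambda^2\mathcal E)$. Take $z=2C_5\Lambda^2m+80\log n$, so that $z\lesssim\Lambda^2\mathcal E$. By (3), $\mathbb Q(\mathcal H^c)\le\exp(-z)$. Markov's inequality gives

$$\mathbb Q\big(\{G>C\Lambda^2\mathcal E+z\}\cap\Xi\big)\le2\exp(-z).$$

By (13) and (3), $\mathbb P(G>C\Lambda^2\mathcal E+z)\le\sqrt2\,n^{-40}+2\exp(-d/B^2)\le n^{-30}$. This is (12). ∎

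### E.3 Proof of Proposition 2

Let $u=P^\perp\mathbf e_i$ and $x=X^\top u$. Then $\Delta\mathbf e_i=\Delta P\mathbf e_i+\Delta u$ and $\Delta u=XJx$. On $\mathcal K$, Lemma 3 gives

$$\|x\|\lesssim\sqrt{\theta/\lambda},\qquad\|\Delta u\|\le\|\Delta_i\|+\sqrt\nu R\lesssim\sqrt{\theta/p}.$$

Let $W(\xi)$ maximize $\xi^\top\Delta u$, and take $Q$ from (9). We have

$$\xi^\top\Delta u\le\|Q\xi\|\|\Delta u\|+\|\xi\|\|Q^\perp X\|_F\|x\|.$$

Since $\mathbb E_\xi\|Q\xi\|^2\lesssim pk$ and $\mathbb E\|\xi\|^2\lesssim d$, it follows that

$$\mathbb E_\xi\sup_{\mathcal K}\xi^\top\Delta u\lesssim\sqrt{r\theta}+\theta\sqrt d/\lambda.$$

The term $\Delta P\mathbf e_i$ contributes at most $\omega$. Substitute Lemma 4 into Lemma 5 and absorb the term $o(1)\omega$. Using $r\le m\le\mathcal E=\theta/A_0$, we get

$$\mathbb E_\xi\sup_{\mathcal K}\xi^\top\Delta\mathbf e_i\le C\theta\Big(\frac1{C_1}+\frac1\Lambda+\frac1{\sqrt{A_0}}+\frac\Lambda{A_0}+o(1)\Big).$$

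With our order of choosing the constants, this is at most $\theta/16$. ∎

## F Proofs of Section 3

### F.1 Proof of Theorem 1

Fix $i\ge1$ and condition on $L_i$, in the event of Proposition 2. Let

$$\zeta(W)=\sum_{j\ne i}(\ell_{ij}-\mathbb E\ell_{ij})(\Delta_{ij}).$$

By Lemma 6(i) and Proposition 2, $\sup_{\mathcal K}(\zeta(W^0)-\zeta(W))$ has mean at most $\theta/8$. The summands of this process are $O(B\rho)$. Their variances sum to $O(p\|\Delta_i-\Delta_i^0\|^2)$, which is $O(\theta)$ by Lemma 3. So by Lemma 6(ii), with probability at least $1-n^{-20}$,

$$\sup_{\mathcal K}\big(\zeta(W^0)-\zeta(W)\big)\le\theta/4+C\sqrt{\theta\log n}+CB\rho\log n\le\theta/2.$$

On $\mathcal C$, Assumption 3 gives

$$0\le F_0(W)-F_i(W)-\zeta(W)\le Cp\|\Delta_i\|^2.$$

At $W^0$ the upper bound is $O(\mathcal E)$, by Lemma 3. Hence every $W\in\mathcal C$ with $\operatorname{ex}_i(W)=\theta$ satisfies

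$$F_0(W)-F_0(W^0)\ge\theta-\theta/2-C\mathcal E>0.$$

By a union bound, this holds for all $i$, together with $\Omega_0$, with probability at least $1-n^{-10}$.

Let $\hat W$ be any minimizer of $F_0$ on $\mathcal C$; one exists by Lemma 1. If $\operatorname{ex}_i(\hat W)>\theta$, the segment from $W^0$ to $\hat W$ would contain a point with $\operatorname{ex}_i=\theta$ and $F_0\le F_0(W^0)$. This is impossible. So $\operatorname{ex}_i(\hat W)\le\theta$ for every $i$. Lemmas 1 and 3 give

$$\|\hat\Delta\|_{2,\infty}\lesssim\sqrt{A_0\lambda\delta/p}\le\sqrt{A_0}\,\frac\delta{\sqrt\nu},\qquad\|\hat\Delta\|_F\le R\lesssim\frac\delta\nu,\qquad\|P^\perp\hat X\|_{2,\infty}^2\lesssim A_0\delta.$$

Choose $A$ large compared with $A_0$. Then every such $\hat W$ lies in $\mathcal C(\rho/2)$.

Finally, let $W\notin\mathcal C$. The segment from $\hat W$ to $W$ contains a point of $\mathcal C\setminus\mathcal C(\rho/2)$, where $F_0>F_0(\hat W)$. By convexity, $F_0(W)>F_0(\hat W)$. This argument applies equally to the original losses, which are convex and agree with the extended ones on $\mathcal C$.

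So the minimizers of (1) are exactly the matrices $\hat W_+-\hat W_-$. The three error bounds follow from the last display and (7). Lemma 2 with $i=0$ gives $Q^\perp\hat X=0$, hence $\operatorname{rank}(\hat M)\le k$. ∎

### F.2 Proof of Proposition 1

Notation in this proof is local. Let $N=r-1$, let $n'=n-1$ be a large multiple of $4N$, and index the coordinates by $0,\dots,n'$. Split $1,\dots,n'$ into $N$ equal blocks. On these coordinates let $S=(\sqrt N/n')H\otimes\mathbf 1\mathbf 1^\top$, where $H$ is the symmetric Sylvester–Hadamard matrix of order $N$. Then $S$ has rank $N$ and norm $1$.

Take orthogonal vectors $u,v$ that vanish at coordinate $0$, have entries $\pm1/\sqrt{n'}$ elsewhere, and sum to zero on each block. Put $\alpha=N/(12\sqrt{n'})$ and

$$\hat u=u\cos\alpha+\mathbf e_0\sin\alpha,\qquad y=\mathbf e_0\cos\alpha-u\sin\alpha,\qquad\tilde v=v+\sqrt{N/n'}\,\mathbf e_0.$$

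Define

$$M^*=\lambda\Big(S+\tfrac{\sqrt N}4\tilde v\tilde v^\top\Big),\qquad\hat M=\lambda\hat u\hat u^\top,\qquad G=\hat u\hat u^\top+S+3\alpha(yv^\top+vy^\top)-2\alpha^2yy^\top.$$

Then $M^*$ has rank $r$ and $\mu\le2$. The vectors $\hat u,y,v$ are orthonormal and lie in the kernel of $S$. So $G\in\partial\|\hat M\|_*$ once $\alpha$ is small.

Let $D=(M^*-\hat M)/\lambda$. For $i,j\ge1$ and $n'\to\infty$, the entries are as follows, up to factors tending to one.

| Entry | $D$ | $G$ |
|---|---|---|
| $(i,j)$ | $S_{ij}+\frac{\sqrt N}4v_iv_j-u_iu_j$ | $S_{ij}+u_iu_j$ |
| $(0,j)$ | $\alpha(3v_j-u_j)$ | $\alpha(3v_j+u_j)$ |
| $(0,0)$ | $-\alpha^2(1-36/\sqrt N)$ | $-\alpha^2$ |

Since $|S_{ij}|=\sqrt N/n'$ and $\sqrt N>90$, the ratios $w_{ij}=G_{ij}/D_{ij}$ lie in $[1/3,3]$ for large $n'$. With these weights, $w_{ij}(\hat M-M^*)_{ij}+\lambda G_{ij}=0$ for all $i,j$. Hence $\hat M$ is the unique minimizer. Its error at $(0,0)$ is at least $\lambda\alpha^2/2\ge r^2\lambda/(300n)$. ∎

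### F.3 Proofs of Corollaries 1 and 2

*Corollary 1.* The loss and the penalty are positively homogeneous, so we may take $\sigma=1$. If $I_{ij}$ is the sampling indicator, then

$$b_{ij}\le I_{ij},\qquad\psi_{ij}=I_{ij}(\mathbf 1\{E_{ij}\le0\}-\tau),\qquad\mathbb E\ell_{ij}(t)=p_{ij}\int_0^t\big(\mathbb P(E_{ij}\le s)-\tau\big)ds.$$

Thus Assumptions 2, 3 and 4(b) hold with $B=1$. Apply Theorem 1 and Remark 2.

For the lower bound, take standard Gaussian errors, shifted to have $\tau$-quantile zero. Consider the $n$ rank-one matrices $(\mathbf 1+\beta\mathbf e_i)\mathbf 1^\top$ with $\beta\le1$, which have $\mu\le4$. They are $\beta$ apart in $\|\cdot\|_\infty$, and their pairwise Kullback–Leibler divergences are at most $np\beta^2$. Fano's inequality applies when $\beta$ is a small multiple of $\sqrt{\log n/(np)}$. ∎

*Corollary 2.* Let $\Delta=\hat M-M^*$ and $E=\hat\Gamma-\Gamma^*=P_Z^\perp\Delta P_Z^\perp$. The rows of $P_Z$ and $U^*$ have norm at most $\sqrt\nu$. Hence

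$$\|E\|_\infty\le\|\Delta\|_\infty+2\sqrt\nu\|\Delta\|_{2,\infty}+\nu\|\Delta\|_F\lesssim\delta,$$

$$\|E\|_{2,\infty}+\sqrt\nu\|E\|\le\|\Delta\|_{2,\infty}+2\sqrt\nu\|\Delta\|_F\lesssim\sqrt{\lambda\delta/p}.$$

Let $\hat\Sigma$ be the diagonal matrix of the leading eigenvalues of $\hat\Gamma$, ordered by modulus. Weyl's inequality gives $\|\hat\Sigma^{-1}\|\le2/\sigma_{\min}$. Moreover,

$$\hat U-U^*U^{*\top}\hat U=(I-U^*U^{*\top})E\hat U\hat\Sigma^{-1}.$$

The rows of this matrix obey the claimed bound. Its spectral norm is $O(\|E\|/\sigma_{\min})$, so $U^{*\top}\hat U$ is within $O(\|E\|/\sigma_{\min})$ of an orthogonal matrix $O$. Replacing $U^{*\top}\hat U$ by $O$ adds $O(\sqrt\nu\|E\|/\sigma_{\min})$ to each row norm. ∎

## G Technical lemmas

**Lemma 6 (Standard inequalities).**

(i) *Symmetrization and contraction* (Ledoux and Talagrand, 1991, Chapters 4 and 6). Let $\phi_j$ be independent random functions on an interval containing $0$, with $\phi_j(0)=0$ and bounded random Lipschitz constants $\beta_j$. Let $\varepsilon_j$ be independent uniform signs. For any bounded set $\mathcal Y$ of vectors with coordinates in this interval,

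$$\mathbb E\sup_{y\in\mathcal Y}\sum_j(\phi_j-\mathbb E\phi_j)(y_j)\le2\,\mathbb E\sup_{y\in\mathcal Y}\sum_j\varepsilon_j\beta_jy_j.$$

With absolute values around both sums, the same holds with constant $4$.

(ii) *Talagrand's inequality* (Klein and Rio, 2005). Let $T$ be the supremum of a separable family of sums of independent centered terms. Suppose the terms are bounded by $b$ in modulus and every sum has variance at most $v$. Then, with probability at least $1-\exp(-z)$,
$$T\le2\,\mathbb ET+C\sqrt{vz}+Cbz.$$

(iii) *Spectral norm* (Bandeira and van Handel, 2016). Let $N$ be a symmetric $n\times n$ matrix whose entries on and above the diagonal are independent, symmetrically distributed and bounded by $b$. If $\max_i\sum_j\mathbb EN_{ij}^2\le v$, then $\mathbb E\|N\|\lesssim\sqrt v+b\sqrt{\log n}$.

**Lemma 7.** Let $\phi_e$ be as in Lemma 6(i), with $\beta_e\lesssim B$ and $\mathbb E\beta_e^2\lesssim p$. Consider any set of symmetric matrices with $\|\Delta\|_*\le s_1$, $\|\Delta\|_F\le s_2$ and $\|\Delta\|_\infty\le s_3$, whose entries lie in the domain of the $\phi_e$. With probability at least $1-\exp(-z)$, uniformly over this set,

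$$\Big|\sum_e(\phi_e-\mathbb E\phi_e)(\Delta_e)\Big|\lesssim s_1\sqrt d+s_2\sqrt{pz}+Bs_3z.$$

In particular, with probability at least $1-\exp(-4n)$,

$$\sup_{\mathcal D}\Big|\sum_e(\phi_e-\mathbb E\phi_e)(\Delta_e)\Big|\lesssim\mathcal T/B.\tag{15}$$

*Proof.* Use Lemma 6(i), the duality of the nuclear and spectral norms, and Lemma 6(iii). The expected supremum is at most $Cs_1(\sqrt d+B\sqrt{\log n})$, which is $O(s_1\sqrt d)$ by (3). Lemma 6(ii) now gives the first claim.

On $\mathcal D$, take $s_1=3\sqrt rR$, $s_2=R$, $s_3=4\rho$ and $z=4n$. Since $B\rho n\le n\le r\lambda\sqrt d/p$, the bound is of order $r\lambda\sqrt d/p=\mathcal T\sqrt d/\lambda\le\mathcal T/B$. ∎
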